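\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,stmaryrd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{theorem}

\newcommand{\AAA}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\FIsoc}{\mathbf{F-Isoc}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
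\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Overconvergence of $F$-isocrystals from sparse sets of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $X$ be a smooth variety over a perfect field $k$ of characteristic $p>0$. An $F$-isocrystal on $X$ often first appears as a \emph{convergent} object, for instance as a step in a slope filtration, whereas the finiteness theorems of rigid cohomology require it to be \emph{overconvergent}. Kedlaya conjectured that the latter property can be tested on the curves in $X$ \cite[Conjecture~5.17]{notes}. Shiho \cite{shiho-curves} had obtained such a criterion when the underlying connection is already known to extend to a strict neighborhood. For finite $k$, Grubb, Kedlaya, and Upton \cite[Theorem~9.7]{gku} used companions to prove it when one dominant pullback makes all restrictions to curves tame. Their argument uses every curve in $X$, and they ask whether an exhaustive sequence of curves would do \cite[Question~10.7]{gku}.

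This paper concerns how few curves are needed. Fix a normal projective compactification of $X$. The main result (Theorem~\ref{T:main}) is that a convergent $F$-isocrystal is overconvergent as soon as it is so on \emph{some set of curves of bounded degree whose closures meet each boundary divisor in a Zariski dense subset}. Nothing is assumed about ramification, and $k$ is any perfect field. On $\AAA^2$, for example, any infinite set of lines through the origin suffices. Instead of bounding the degree, one may require the branches of the curves to be dense in the space of arcs transversal to the boundary. The theorem of \cite{gku} follows, without its tameness hypothesis (Corollary~\ref{C:all curves}). We also prove that in a smooth family of punctured curves, the fibers on which an $F$-isocrystal is overconvergent form a Zariski closed set (Theorem~\ref{T:closed}). The bound on the degree cannot simply be dropped: Theorem~\ref{T:counterexample} gives a counterexample over every finite field, which also answers \cite[Question~10.7]{gku} in the negative.

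The proof takes place at the boundary and does not use companions. We filter a family of Frobenius modules so that each graded piece has a basis fixed by an operator built from Dwork's $\psi$. Such a basis is overconvergent on every overconvergent fiber, and its defining equation forces a radius of overconvergence independent of the fiber. A linear calculation then handles both extensions and descent from the perfection of the base. The principle that fixed vectors of $\psi$ overconverge goes back to Dwork, and is familiar for $(\varphi,\Gamma)$-modules from Cherbonnier--Colmez \cite{cc}. The filtration is a variant of the PBQ filtration of Chiarellotto--Tsuzuki \cite{ct}, whose overconvergence is due to Tsuzuki \cite{tsuzuki}, and its lattices are modeled on Blickle's minimal $\gamma$-sheaves \cite{blickle}. The main external inputs are the $p$-adic local monodromy theorem, Kedlaya's full faithfulness theorem, and Shiho's purity theorem.

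\section{Overconvergence along a divisor}

We begin by reducing overconvergence to a condition at finitely many divisors.

\begin{notation}
A \emph{variety} is an integral separated $k$-scheme of finite type, and $X$ is always a smooth variety. As in \cite[\S 2]{notes}, $\FIsoc(X)$ and $\FIsoc^\dagger(X)$ are the categories of convergent and overconvergent $F$-isocrystals. For an open immersion $X \to \ol X$, $\FIsoc(X,\ol X)$ is the category of those overconvergent within $\ol X$.

Unless a field of definition is specified, a \emph{curve in $X$} is an integral locally closed subscheme of $X_{\ol k}$ of dimension $1$. We say that $\calE \in \FIsoc(X)$ is \emph{overconvergent on} a curve if its pullback to the normalization is overconvergent.
\end{notation}

\begin{lemma} \label{L:known}
Let $X \to \ol X$ be an open immersion of varieties.
\begin{enumerate}
\item[(a)] The functor $\FIsoc(X,\ol X) \to \FIsoc(X)$ is fully faithful. Hence its essential image is closed under direct summands, and membership in it is Zariski local on $\ol X$.
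\item[(b)] If $f: \ol Y \to \ol X$ is finite flat, and \'etale over $X$, then $f_*$ takes $\FIsoc(f^{-1}X,\ol Y)$ to $\FIsoc(X,\ol X)$.
\item[(c)] An object of $\FIsoc(X)$ whose restriction to a dense open subscheme $U$ lies in $\FIsoc^\dagger(U)$ belongs to $\FIsoc^\dagger(X)$.
\item[(d)] Suppose that $\ol X$ is smooth and $\ol X \setminus X$ is a smooth divisor. If $Z \subset \ol X \setminus X$ is closed of codimension at least $2$ in $\ol X$, then $\FIsoc(X,\ol X) \to \FIsoc(X,\ol X \setminus Z)$ is an equivalence.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), (b), (c), see \cite[Theorem~5.3, Remark~2.8, Corollary~5.9]{notes}. For (d), see \cite[Theorem~3.1]{shiho-purity}.
\end{proof}

\begin{defn}
Let $v$ be a divisorial valuation of $k(X)$. Consider smooth models $\ol U$ of $k(X)$ on which $v$ is defined by a smooth prime divisor $D$, with $U = \ol U \setminus D$ open in $X$. Any two of these agree near the generic point of $D$. We say that $\calE \in \FIsoc(X)$ is \emph{overconvergent along $v$}, or \emph{along $D$}, if $\calE|_U \in \FIsoc(U,\ol U)$ for some such model.
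\end{defn}

\begin{lemma} \label{L:finite descent}
Let $f: Y \to X$ be a dominant, generically finite morphism of smooth varieties, and let $v'$ extend $v$ to $k(Y)$. Then $\calE$ is overconvergent along $v$ if and only if $f^*\calE$ is overconvergent along $v'$.
\end{lemma}
\begin{proof}
Necessity is functoriality. For sufficiency we may thus enlarge $k(Y)$ to $L^{1/p^n}$, with $L/k(X)$ finite Galois. Since an $F$-isocrystal is isomorphic to its Frobenius pullback, we may then take $k(Y) = L$. By conjugation, $f^*\calE$ is overconvergent along every extension of $v$. After shrinking $\ol U$ around the generic point of $D$, its normalization in $L$ is smooth over $k$, finite flat over $\ol U$, and \'etale over $U$. As $\calE|_U$ is a summand of $f_*f^*\calE|_U$, Lemma~\ref{L:known}(a,b) applies.
\end{proof}

\begin{lemma} \label{L:divisors suffice}
Let $\ol X$ be a normal projective compactification of $X$. If $\calE \in \FIsoc(X)$ is overconvergent along every prime divisor contained in $\ol X \setminus X$, then $\calE \in \FIsoc^\dagger(X)$.
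\end{lemma}
\begin{proof}
By \cite[Theorem~1]{covers}, there is a finite morphism $f: \ol X \to \PP^n$, \'etale over $\AAA^n$, with $U = f^{-1}(\AAA^n) \subseteq X$. By hypothesis $\calE$ is overconvergent along each divisor above the hyperplane at infinity; for those meeting $X$, this is automatic. By Lemma~\ref{L:known}(b,d), $f_*(\calE|_U) \in \FIsoc^\dagger(\AAA^n)$. Its pullback has $\calE|_U$ as a summand, so we conclude by Lemma~\ref{L:known}(a,c).
\end{proof}

Over finite fields, we will construct curves as follows.

\begin{lemma} \label{L:bertini}
Suppose that $k$ is finite. Let $Y \subseteq \PP^n$ be a geometrically irreducible closed subvariety of dimension at least $2$, and let $\phi$ be a function on a finite subscheme $Z \subset \PP^n$. There is a hypersurface $H \not\supseteq Y$ such that $H \cap Y$ is geometrically irreducible and $H \cap Z$ is the zero scheme of $\phi$.
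\end{lemma}
\begin{proof}
The condition on $Z$ has positive density, and the others have density $1$ by \cite[Theorem~1.1]{cp}.
\end{proof}

\section{Frobenius modules in families}

We next set up the local objects which describe a family of punctured discs.

\begin{notation}
Let $q$ be a power of $p$, and let $A$ be a perfect domain with fraction field $\kappa$. A \emph{point} $x$ is a homomorphism from $A$ to a perfect field $\kappa_x$; the inclusion into $\kappa$ is denoted by $\eta$. A set $\Sigma$ of points is \emph{dense} if their kernels have zero intersection.

Let $\Gamma_A^\circ$ be the $p$-adic completion of $W(A)((t))$, and put $\Gamma_A = \Gamma_A^\circ[p^{-1}]$ and $\Gamma_A^+ = W(A)\llbracket t \rrbracket[p^{-1}]$. For $f = \sum f_it^i \in \Gamma_A$ and $r \geq 0$, put
\[
|f|_r = \sup_i |f_i|\, p^{r \max(0,-i)}, \qquad |f| = |f|_0,
\]
where $|p| = p^{-1}$. These functions are submultiplicative, and $|f|_r = \sup_{x \in \Sigma} |f(x)|_r$ if $\Sigma$ is dense. Let $\Gamma_A^\dagger$ consist of those $f$ with $|f|_r < \infty$ for some $r>0$; it is a field if $A$ is. Put $\theta = t\frac{d}{dt}$, and extend the $q$-Frobenius $\varphi$ of $W(A)$ by $\varphi(t) = t^q$.

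To \emph{shrink} $A$ is to invert a nonzero element; we then discard the points at which it vanishes. Write $K, \Gamma^\circ, \Gamma, \Gamma^+$ for the direct limits of $W(A)[p^{-1}], \Gamma_A^\circ, \Gamma_A, \Gamma_A^+$ under shrinking. Then $K$ is a field, and $\Gamma^\circ$ is a discrete valuation ring with uniformizer $p$ and fraction field $\Gamma$. By Weierstrass preparation and division, each nonzero element of $\Gamma^+$ is a unit times a distinguished polynomial $g$, and $\Gamma^+/(g) = K[t]/(g)$. In particular, $\Gamma^+$ is a principal ideal domain.
\end{notation}

\begin{defn}
A \emph{module} is a finite-dimensional $\Gamma$-vector space $M$ with a derivation $\theta$ and a semilinear map $\varphi$ taking bases to bases, such that $\theta\varphi = q\varphi\theta$. We write bases as rows, and define the matrices of a basis $e$ by $\theta e = eN$ and $\varphi e = e\Phi$. They satisfy
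\begin{equation} \label{eq:compatible}
N\Phi + \theta\Phi = q\Phi\varphi(N).
\end{equation}
We always shrink $A$ so that the finitely many matrices in use are defined over $\Gamma_A$. This gives a free $\Gamma_A$-module $M_A$ with fibers $M_x$ over $\Gamma_{\kappa_x}$, all normed by means of a basis.

We have
\begin{equation} \label{eq:decomposition}
M = \bigoplus_{a=0}^{q-1} t^a\varphi(M), \qquad \theta(t^a\varphi(m)) = t^a\varphi((a+q\theta)m).
\end{equation}
Define $\psi(\sum_a t^a\varphi(m_a)) = m_0$. Then $\psi\theta = q\theta\psi$, and $\psi(eU) = e\psi(\Phi^{-1}U)$ for any matrix $U$.
\end{defn}

\begin{defn}
A module is \emph{isoclinic of slope $\lambda \in \ZZ$} if $p^{-\lambda}\varphi$ and $p^\lambda\psi$ are power-bounded. Equivalently, the matrices of the $(p^{-\lambda}\varphi)^j$ and their inverses are bounded, so this is the usual notion for $M_\eta$. A module is \emph{admissible} if it has a filtration whose successive quotients are isoclinic with increasing integer slopes. Admissibility passes to subquotients, duals, tensor products, and fibers.

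We call $M$ \emph{semistable} if it has a basis for which $N,\Phi,\Phi^{-1}$ have entries in $\Gamma^+$; we then fix such a basis and write $M^+$ for its $\Gamma^+$-span. Similarly, $M_x$ is \emph{overconvergent} if it has a basis whose matrices have entries in $\Gamma_{\kappa_x}^\dagger$, and we write $M_x^\dagger$ for the span over that field. A \emph{lattice} is the $\Gamma^\circ$-span of a basis.
\end{defn}

\begin{lemma} \label{L:lattices}
Let $M$ be an admissible module.
\begin{enumerate}
\item[(a)] If its slopes are at most $\lambda$, it has a lattice stable under $\theta$ and $p^\lambda\psi$.
\item[(b)] If $M$ is semistable, every lattice has a basis which is also a basis of $M^+$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), the connection matrix of $\varphi^j(e)$ is $q^j\varphi^j(N)$, which is integral for large $j$; so $\theta$ is power-bounded. The operator $p^\lambda\psi$ is power-bounded on the graded pieces, hence on $M$ by the ultrametric inequality. Starting from any lattice $L$, take $\sum_{i,j} \theta^i(p^\lambda\psi)^jL$.

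For (b), it suffices to pass from a lattice $L'$ with such a basis to a lattice $L$ with $pL' \subseteq L \subseteq L'$. The residue field of $\Gamma^\circ$ is the fraction field of the discrete valuation ring $\varinjlim A\llbracket t \rrbracket$. After a change of basis in $\GL_n(W(A)\llbracket t \rrbracket)$, the subspace $L/pL'$ is therefore spanned by some of the basis vectors. Multiply the others by $p$.
\end{proof}

Modules can be pulled back along a substitution $t = g(u)$, where $g \in uA[u]$ is nonzero and its nonzero coefficients are units. As usual, one lifts $g$ and changes the Frobenius lift using the Taylor series of the connection. This preserves slopes and overconvergence.

\begin{lemma} \label{L:local known}
Suppose that $A = \kappa$ is a field.
\begin{enumerate}
\item[(a)] A morphism $M_1 \to M_2$ of overconvergent modules takes $M_1^\dagger$ into $M_2^\dagger$.
\item[(b)] Any finitely many overconvergent modules become semistable over a finite separable extension $\kappa'((u))$ of $\kappa((t))$, in which $t = g(u)$ is a polynomial.
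\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is \cite[Theorem~5.1]{ff}. For (b), by the local monodromy theorem of Andr\'e, Kedlaya, and Mebkhout, after a finite separable extension each module has a basis over the Robba ring with constant $N$ and $\Phi$ \cite[Proposition~3.1 and the ensuing remark]{curve}. Write this basis as $eG$, with $e$ an overconvergent basis. By \cite[Proposition~4.2]{curve}, $G = G_1G_2$ with $G_1$ invertible over $\Gamma_{\kappa'}^\dagger$ and $G_2$ invertible on the open unit disc. The matrices $N,\Phi,\Phi^{-1}$ of $eG_1$ are bounded and have no negative powers of $u$, as required. Finally, the series expressing $t$ in terms of $u$ has nonzero derivative, so by Hensel's lemma a change of uniformizer replaces it with a truncation.
\end{proof}

\section{Dwork bases}

We now construct vectors, defined in the whole family, which are overconvergent wherever the module is.

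\begin{defn}
Let $M$ be admissible with largest slope $\lambda$. A linearly independent tuple $e$ in $M$ is a \emph{Dwork tuple} if
\begin{equation} \label{eq:dwork}
e = \sum_{i=0}^I \theta^i\psi(eB_i)
\end{equation}
for some square matrices $B_i$ over $\Gamma^+[t^{-1}]$ with $|B_i| \leq p^{-\lambda}$. A \emph{Dwork basis} is a basis which is a Dwork tuple and has $|N| \leq 1$. We call $M$ \emph{primitive} if it has a Dwork basis.
\end{defn}

\begin{lemma} \label{L:dwork exists}
Every nonzero admissible module $M$ has a nonzero primitive submodule with the same largest slope.
\end{lemma}
\begin{proof}
Rescale $\varphi$ so that $\lambda = 0$, and choose a lattice $L_0$ stable under $\theta$ and $\psi$. Let $L_1$ be the set of initial terms of sequences $v_0,v_1,\dots$ in $L_0$ with $\psi v_{j+1} = v_j$. It is a $\Gamma^\circ$-module, since $v_j$ may be replaced with $\varphi^j(f)v_j$, and $\psi L_1 = L_1$.

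Let $M/M''$ be the quotient of slope $0$, and let $\ol v$ be a nonzero element of it. Choose bounded lifts $u_j \in M_A$ of the $\varphi^j\ol v$. The elements $\psi u_{j+1} - u_j$ lie in $M''$, where the powers of $\psi$ tend to $0$. Hence the limits $v_j = \lim_i \psi^iu_{i+j}$ exist and are bounded, with $\psi v_{j+1} = v_j$. After scaling them, we see that $L_1$ has nonzero image in $M/M''$.

The $\Gamma^\circ$-module $L = \sum_i \theta^iL_1$ is stable under $\theta$ and $\psi$. Thus $M' = L[p^{-1}]$ is contained in the span of $\varphi(M')$, and by dimensions it is a submodule. Each element of $L$ has the form $\sum \theta^i\psi(v_i)$ with $v_i \in L$. A basis $e$ of $L$ therefore satisfies \eqref{eq:dwork} for some matrices $B^0_i$ over $\Gamma_A^\circ$, and its matrices $N$ and $\Phi^{-1}$ are integral. It remains to make the pole orders of the $B_i$ finite.

For integral matrices $U$ and $B = (B_0,\dots,B_I)$, put
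\begin{equation} \label{eq:T}
T_B(U) = \sum_i (\theta+N)^i\psi(\Phi^{-1}UB_i).
\end{equation}
We seek $U \equiv 1 \pmod p$ and $B$ of finite pole order with $T_B(U) = U$; then $eU$ is a Dwork basis. The operator $T = T_{B^0}$ fixes $1$. Modulo $p$, it takes pole order at most $d$ to pole order at most $d/q + c$, for a constant $c$. So there is a $d_1$ such that, for each integral $Y$, the pole order of $T^jY$ modulo $p$ is at most $d_1$ for large $j$. Moreover, the Leibniz rule gives, for each integral matrix $C$,
\[
C = T_{B(C)}(1), \qquad B(C)_i = \sum_j (-1)^j\binom{i+j}{j}B^0_{i+j}\varphi(\theta^jC).
\]
Choose $d_2$ bounding the pole orders modulo $p$ of $B^0$, and of $B(C)$ for all $C$ of pole order at most $d_1$ modulo $p$.

Start with $U = 1$ and with a tuple $B \equiv B^0 \pmod p$ of pole order at most $d_2$. Suppose that $T_B(U) - U = p^mY$ with $m \geq 1$ and $Y$ integral. Take $j$ large, put $C = T^jY$, and choose $B' \equiv B(C) \pmod p$ of pole order at most $d_2$. Replacing $(U,B)$ with
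\[
\bigl(U + p^m(Y + TY + \cdots + T^{j-1}Y),\ B - p^mB'\bigr)
\]
makes $T_B(U) - U$ divisible by $p^{m+1}$. The limit of this process is the desired pair.
\end{proof}

\begin{lemma} \label{L:dwork regular}
Let $e$ be a Dwork tuple in $M$ which spans a submodule $M'$.
\begin{enumerate}
\item[(a)] If $M$ is semistable, then $e$ lies in $M^+[t^{-1}]$. The intersection and the image of $M^+$ make $M'$ and $M/M'$ semistable.
\item[(b)] If $M_x$ is overconvergent, then $e(x)$ lies in $M_x^\dagger$. Its connection matrix has entries in $\Gamma_{\kappa_x}^\dagger$, and $(M/M')_x$ is overconvergent.
\end{enumerate}
\end{lemma}
\begin{proof}
Again assume $\lambda = 0$, and choose a lattice containing $e$ and stable under $\theta$ and $\psi$. In case (a), choose a basis $f$ of it by Lemma~\ref{L:lattices}(b). In case (b), specialize at $x$ and choose a basis $f$ of the lattice in the dense subspace $M_x^\dagger$.

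Write $e = fU$. Then $U = T_B(U)$, with $T_B$ formed as in \eqref{eq:T} from the integral matrices $N,\Phi^{-1}$ of $f$. Let $d \geq 0$ bound the pole orders of the $B_i$, and let $d_m \geq 0$ be the pole order of $U$ modulo $p^m$. In case (a) we get $d_m \leq (d_m+d)/q$, so $d_m \leq d$. In case (b) we get $d_m \leq d_m/q + O(m)$, so $d_m = O(m)$. This proves the first assertions.

It follows that $M^+ \cap M'$, respectively $M_x^\dagger \cap M'_x$, is a direct summand of rank $\dim M'$. In an adapted basis the matrices are block triangular, which gives the rest.
\end{proof}

\section{A uniform radius of overconvergence}

The equation \eqref{eq:dwork} expresses $\Phi$, and then $\varphi(N)$, in terms of $N$ with no loss of radius. The reason is that the projector $\varphi\psi$ is a function of $\theta$.

\begin{lemma} \label{L:projector}
Let $M$ be a module with a basis for which $|N| \leq 1$. Define $h \in Y\ZZ\llbracket Y \rrbracket$ by $h^2+h = Y$. There is a polynomial $g$ over $\QQ$ such that, on $M_A$ and on every $M_x$, the operator $y = g(\theta)^2 - g(\theta)$ has norm less than $1$ and
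\[
\varphi\psi = (g(\theta) + h(y))(1+2h(y))^{-1}.
\]
\end{lemma}
\begin{proof}
Put $u(Y) = \prod_{0<b<q}(1-Y/b)$. Then $u(qY) \in 1 + p\ZZ_p[Y]$. For $0<a<q$, since $\binom{q-1}{a}$ is prime to $p$, we have
\[
u(a+qY) = \pm\frac{qY}{a}\binom{q-1}{a}^{-1}\prod_{0<b<q,\ b \neq a}\Bigl(1 - \frac{qY}{b-a}\Bigr) \in p\ZZ_p[Y].
\]
By \eqref{eq:decomposition}, for $g = u^{p^m}$ the operators $\epsilon = g(\theta) - \varphi\psi$ and $y$ have norm at most $p^{-m}|\Phi||\Phi^{-1}|$. Take $m$ so large that this is less than $1$. On the image of $\varphi\psi$ we have $y = \epsilon^2+\epsilon$ and $h(y) = \epsilon$. On its kernel we have $y = \epsilon^2-\epsilon$ and $h(y) = -\epsilon$. The formula holds in both cases.
\end{proof}

\begin{lemma} \label{L:uniform}
Let $N$ be the connection matrix of a Dwork basis $e$ of $M$. If $N(x)$ has entries in $\Gamma_{\kappa_x}^\dagger$ for all $x$ in a dense set $\Sigma$, then $M_\eta$ is overconvergent.
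\end{lemma}
\begin{proof}
Given any sequence of points $x_m$ and any positive numbers $r_m \to 0$, put
\[
\|f\|_s = \limsup_m |f(x_m)|_{sr_m} \qquad (f \in \Gamma_A,\ s>0).
\]
Then $\|\varphi f\|_s = \|f\|_{qs}$, and
\begin{equation} \label{eq:convex}
\|f\|_s < \infty,\ s'<s \quad \Longrightarrow \quad \|f\|_{s'} \leq |f|.
\end{equation}
Indeed, the terms of pole order at most $d$ contribute at most $|f|$. The others contribute at most $(\sup_{i<-d}|f_i|)^{1-s'/s}\|f\|_s^{s'/s}$, which tends to $0$ as $d \to \infty$. Let $\calS$ be the ring of those $f$ with $\|f\|_s < \infty$ for all $s<1$. It is stable under $\theta$ and contains $\Gamma_A^+[t^{-1}]$.

We claim that \emph{if $N$ has entries in $\calS$, then so do $\Phi$, $\Phi^{-1}$, and $\varphi(N)$.} In coordinates, the operator $y$ of Lemma~\ref{L:projector} is a finite sum $\sum_i Y_i\binom{t\,d/dt}{i}$ with matrices $Y_i$ over $\calS$. Evaluating it on $1,t,t^2,\dots$ shows that $|Y_i|<1$. Fix $s<1$. By \eqref{eq:convex}, for large $m$ the operator norm of $y$ on $M_{x_m}$ with respect to $|\cdot|_{sr_m}$ is less than $1$. The corresponding norms of $\theta$ are bounded as $m \to \infty$, hence so are those of $\varphi\psi$ by Lemma~\ref{L:projector}. Applying $\varphi$ to \eqref{eq:dwork} gives
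\[
e\Phi = \sum_i q^{-i}\theta^i\varphi\psi(eB_i),
\]
so $\Phi$ has entries in $\calS$. Choose $\Phi'$ over $\Gamma_A^+[t^{-1}]$ with $|1-\Phi\Phi'|<1$. Then $\|1-\Phi\Phi'\|_s<1$ by \eqref{eq:convex}, and the geometric series shows that $\Phi^{-1}$ has entries in $\calS$. The claim follows from \eqref{eq:compatible}.

For each $x \in \Sigma$ we have $|N(x)|_r \leq p$ for small $r>0$. Suppose that no single $r$ works for all $x$. We can then choose $x_m \in \Sigma$ and $r_m \to 0$ with
\[
|N(x_m)|_{r_m} \leq p < |N(x_m)|_{3r_m/2}.
\]
The claim gives $\|N\|_s<\infty$ for all $s<q$. Since $q \geq 2$, \eqref{eq:convex} yields $\|N\|_{3/2} \leq 1$, a contradiction.

By density, $|N|_r \leq p$ for some $r>0$. The claim, applied with $x_m = \eta$ for all $m$, now shows that $\Phi$ and $\Phi^{-1}$ also have entries in $\Gamma_\kappa^\dagger$.
\end{proof}

\begin{cor} \label{C:graded}
Let $M$ be admissible, with $M_x$ overconvergent for all $x$ in a dense set $\Sigma$. Then $M$ has a finite filtration by submodules $M_i$ such that each $(M_i/M_{i-1})_\eta$ is overconvergent, as is each $(M/M_i)_x$ for $x \in \Sigma$.
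\end{cor}
\begin{proof}
Apply Lemmas~\ref{L:dwork exists}, \ref{L:dwork regular}(b), and \ref{L:uniform}, then induct on the dimension.
\end{proof}

\section{A calculation with polar parts}

In this section, $P$ is an admissible semistable module.

\begin{defn}
Put $V(P) = P_A/P_A^+$. A basis of $P^+$ identifies this Banach space with the tuples of series involving only negative powers of $t$. The operators $\theta,\varphi,\psi$ act on it, and \eqref{eq:decomposition} holds there. Shrinking $A$ embeds $V(P)$ isometrically into the new space.

By Lemmas~\ref{L:dwork exists} and \ref{L:dwork regular}(a) applied to $P^\vee$, the module $P$ has a filtration whose graded pieces are semistable with primitive duals. It induces a filtration of $V(P)$ whose graded pieces are the corresponding spaces of polar parts. We call it a \emph{standard filtration}.
\end{defn}

\begin{lemma} \label{L:identities}
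Suppose that $P^\vee$ is primitive with largest slope $\lambda$. Put $\gamma = p^{-\lambda}$ and $V = V(P)$. There are a Banach space $V'$ and bounded $\QQ_p$-linear maps
\[
\rho, Q_0: V \to V', \qquad Q: V' \to V', \qquad Q_1: V' \to V, \qquad Q_2: V \to V
\]
such that
\begin{equation} \label{eq:identities}
\rho = Q\rho\varphi + Q_0\theta, \qquad 1 = Q_1\rho + Q_2\theta.
\end{equation}
The norm of $\varphi^j$ is $O(\gamma^{-j})$, that of $Q$ is at most $\gamma$, and $|Q^jy| = o(\gamma^j)$ for each $y \in V'$. The same holds at every point, compatibly with specialization.
\end{lemma}
\begin{proof}
The bound on $\varphi^j$ is dual to Lemma~\ref{L:lattices}(a). Let $e$ be a Dwork basis of $M = P^\vee$; it lies in $M^+[t^{-1}]$. For $w \in P$ and $m \in M$, we have $\langle w,\psi m\rangle = \psi\langle\varphi w,m\rangle$ and
\begin{equation} \label{eq:parts}
\langle w,\theta^im\rangle = \theta^i\langle w,m\rangle - \sum_{a+b=i-1}\theta^a\langle\theta w,\theta^bm\rangle.
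\end{equation}
For large $d$, put $V' = (\Gamma_A/t^{-d}\Gamma_A^+)^{\dim M}$ and
\[
\rho w = \langle w,e\rangle, \qquad Qy = \sum_i\theta^i\psi(yB_i), \qquad Q_0w = -\sum_i\sum_{a+b=i-1}\theta^a\langle w,\theta^b\psi(eB_i)\rangle.
\]
These maps are well defined, and pairing \eqref{eq:dwork} with $w$ gives the first identity. The operator $p^{-\lambda}Q$ has norm at most $1$ and lowers every finite pole order exceeding $d$. Hence its powers tend to $0$ pointwise.

Next consider the quotient of $M^+[t^{-1}]$ by the $\Gamma^+[t^{-1}]$-span of all $\theta^ie$. Its annihilator is stable under $\theta$, and is generated by a distinguished polynomial $g$ with $g(0) \neq 0$. Then $g$ divides $dg/dt$ in $K[t]$, so $g=1$. A basis $f$ of $M^+$ can therefore be written as $\sum_i\theta^i(eC_i)$, with $C_i$ over $\Gamma^+[t^{-1}]$.

By \eqref{eq:parts}, this expresses $\langle w,f\rangle$ in terms of $\langle w,e\rangle$ and $\theta w$. Replacing the latter two with the truncations representing their classes in $V'$ and $V$ causes an error of bounded pole order. We obtain bounded maps $Q_1',Q_2'$ and an integer $d'$ such that for all $w \in V$,
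\[
u = w - Q_1'\rho w - Q_2'\theta w \in t^{-d'}P_A^+/P_A^+.
\]
By \eqref{eq:compatible} at $t=0$, the residue of $P^+$ is nilpotent, so $\theta$ is invertible on $t^{-d'}P_A^+/P_A^+$. If $\tau$ is the truncation onto this subspace, then
\[
u = \theta^{-1}\tau(\theta w - \theta Q_1'\rho w - \theta Q_2'\theta w).
\]
This gives the second identity. All of these formulas can be specialized.
\end{proof}

\begin{lemma} \label{L:rigid}
Let $w_j \in V(P)$ be a sequence whose norms $a_j$ grow at most exponentially. Suppose that for some $\epsilon_j \to 0$,
\[
|\theta w_j| \leq \epsilon_ja_j, \qquad |\varphi w_{j+1} - w_j| \leq \epsilon_ja_j.
\]
Then $w_j = 0$ for all large $j$.
\end{lemma}
\begin{proof}
Suppose not. For large $j$ we have $a_j = |\varphi w_{j+1}|$, so $a_j$ is also eventually bounded below by an exponential. List the numbers $\gamma$ of the graded pieces of a standard filtration, together with one very small and one very large positive number. There are consecutive members $\gamma_- < \gamma_+$ of this list such that $a_j$ is $o(\gamma_+^j)$ but is not $o(\gamma_-^j)$. Put
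\[
\mu(n) = \min(\gamma_-^n,\gamma_+^n) \quad (n \in \ZZ), \qquad b_j = \sup_i a_i\mu(j-i).
\]
Then
\[
a_j \leq b_j, \qquad \gamma_-b_j \leq b_{j+1} \leq \gamma_+b_j, \qquad b_j = o(\gamma_+^j), \qquad b_i\mu(j-i) \leq b_j,
\]
the last because $\mu(m)\mu(n) \leq \mu(m+n)$. If $a_j = o(b_j)$, then $b_j \leq \max(c\gamma_-^j, b_j/2)$ for a constant $c$ and all large $j$. This would give $a_j = o(\gamma_-^j)$, which is false.

For a contradiction, it thus suffices to prove the following: \emph{if $u_j \in V(P)$ is $O(b_j)$, while $\theta u_j$ and $\delta_j = \varphi u_{j+1} - u_j$ are $o(b_j)$, then $u_j$ is $o(b_j)$.} This assertion passes to extensions: apply it in the quotient, subtract lifts of size $o(b_j)$, and apply it in the subspace. We may therefore assume that Lemma~\ref{L:identities} applies, with $\gamma \geq \gamma_+$ or $\gamma \leq \gamma_-$.

If $\gamma \geq \gamma_+$, then $\varphi^iu_{j+i} \to 0$ as $i \to \infty$. Hence $u_j = -\sum_{i \geq 0}\varphi^i\delta_{j+i}$, which is $o(b_j)$ because $\gamma^{-i}b_{j+i} \leq b_j$.

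If $\gamma \leq \gamma_-$, then \eqref{eq:identities} gives $\rho u_{j+1} = Q\rho u_j + \delta'_j$ with $\delta'_j = o(b_j)$. For $j>m$,
\[
\rho u_j = Q^{j-m}\rho u_m + \sum_{m \leq i<j}Q^{j-1-i}\delta'_i.
\]
For fixed $m$, the first term is $o(\gamma^j)$, hence $o(b_j)$. The sum has norm at most $b_{j-1}\sup_{i \geq m}|\delta'_i|/b_i$. Thus $\rho u_j = o(b_j)$, and the second identity in \eqref{eq:identities} gives $u_j = o(b_j)$.
\end{proof}

The first part of the next statement is a variant of de Jong's theorem on homomorphisms of $F$-crystals \cite{dejong-bt}.

\begin{cor} \label{C:theta}
The operator $\theta$ on $V(P)$ is injective. If $A$ is a field, its image contains the class of every element of $P^+ \otimes \Gamma_A^\dagger$.
\end{cor}
\begin{proof}
Since $\theta$ is power-bounded, \eqref{eq:decomposition} shows that it has a bounded inverse on $\ker\psi \subseteq V(P)$. If $\theta w = 0$, it follows that $w = \varphi\psi w$ and $\theta\psi w = 0$. Lemma~\ref{L:rigid} applies to $w_j = \psi^jw$, so $w = \varphi^jw_j = 0$.

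Let $\omega$ be the class of an overconvergent element. As $\psi^j$ kills $t^{1-q^j}P^+/P^+$, we have $|\psi^j\omega| = O(c^jp^{-rq^j})$ for some $c,r>0$. Hence the series
\[
w = \sum_{j \geq 0}q^{-j}\varphi^j\theta^{-1}(1-\varphi\psi)\psi^j\omega
\]
converges, and $\theta w = \omega$.
\end{proof}

\begin{lemma} \label{L:solve}
Let $v,\omega \in V(P)$. If the system $(\varphi-1)w = v$, $\theta w = \omega$ has a solution in $V(P_x)$ for a dense set of points $x$, then after shrinking $A$ it has a solution in $V(P)$.
\end{lemma}
\begin{proof}
Solutions are unique at each point, by Corollary~\ref{C:theta}. We may thus solve in a quotient, subtract a lift, and continue in the submodule; this reduces us to the case of Lemma~\ref{L:identities}. If $\gamma>1$, put $w = -\sum_{j \geq 0}\varphi^jv$. If $\gamma \leq 1$, put
\[
w = Q_1\sum_{j \geq 0}Q^j(Q\rho v + Q_0\omega) + Q_2\omega.
\]
These series converge and commute with specialization. Any solution at $x$ is given by the same formula; in the second case this follows from \eqref{eq:identities}. So $w$ solves the system on a dense set, hence identically.
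\end{proof}

\section{Semistability in families}

We can now put the graded pieces of Corollary~\ref{C:graded} back together.

\begin{lemma} \label{L:extension}
Let $0 \to M_1 \to M \to M_2 \to 0$ be an exact sequence of admissible modules, with $M_1$ and $M_2$ semistable. If $M_x$ is overconvergent for a dense set of points $x$, then $M$ is semistable.
\end{lemma}
\begin{proof}
Put $P = \Hom(M_2,M_1)$, and choose a linear section $s \in \Hom(M_2,M)$. Then $(\varphi-1)s$ and $\theta s$ lie in $P$. Their classes $v,\omega \in V(P)$ satisfy $\theta v = (q\varphi-1)\omega$.

At each given point, Lemma~\ref{L:local known}(a) provides an overconvergent linear section $s^\dagger$. Since $\omega(x) = \theta(s(x)-s^\dagger) + \theta s^\dagger$, Corollary~\ref{C:theta} gives $w_x \in V(P_x)$ with $\theta w_x = \omega(x)$. Then $\theta$ kills $(\varphi-1)w_x - v(x)$, which is therefore zero. By Lemma~\ref{L:solve}, there is $w \in P$ such that $(\varphi-1)(s-w)$ and $\theta(s-w)$ lie in $P^+$. Take $M^+ = M_1^+ \oplus (s-w)M_2^+$.
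\end{proof}

\begin{lemma} \label{L:spread}
If $M$ is admissible and $M_\eta$ is semistable, then $M$ is semistable.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{L:dwork exists}, Lemma~\ref{L:dwork regular}(a) over $\kappa$, and Lemma~\ref{L:extension} with the dense set $\{\eta\}$. By induction, we may assume that $M$ is primitive. Multiplying a Dwork basis by a power of $t$ gives a basis $e$ of $M$ contained in $M_\eta^+$.

The $\Gamma_\kappa^+$-span $\Lambda$ of $e$ contains $gM_\eta^+$ for some monic polynomial $g$, say of degree $a<q^j$. For $m \in M_\eta^+$ we have $\psi^j(t^{-a}g\varphi^jm) = m$, while $\psi^j(t^{-a}M_\eta^+) \subseteq M_\eta^+$. Hence $M_\eta^+ = \psi^j(t^{-a}\Lambda)$. It is thus generated by the entries of the tuples $\psi^j(t^{b-a}e)$ for $0 \leq b<q^j$, which belong to $M$.

The coordinates of these generators in the basis $e$ lie in $\Gamma \cap \Frac\Gamma_\kappa^+$. This intersection is $\Frac\Gamma^+$: for $f \in \Gamma$, the condition that a polynomial times $f$ have no polar part is a linear system over the field $K$. The $\Gamma^+$-span of the generators is therefore free of rank $\dim M$. A basis of it is a basis of $M_\eta^+$, so its matrices $N,\Phi,\Phi^{-1}$ have entries in $\Gamma \cap \Gamma_\kappa^+ = \Gamma^+$.
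\end{proof}

\begin{theorem} \label{T:local}
Let $M$ be admissible, with $M_x$ overconvergent for a dense set of points $x$.
\begin{enumerate}
\item[(a)] There are a finite extension $\kappa'/\kappa$ and a polynomial $g \in u\kappa'[u]$ with $g' \neq 0$ such that the pullback of $M$ along $t = g(u)$ is semistable. Here $A$ is replaced with a shrinking $A'$ of its integral closure in $\kappa'$.
\item[(b)] After shrinking $A$, the fiber $M_x$ is overconvergent whenever $\kappa_x$ is algebraically closed.
\end{enumerate}
\end{theorem}
\begin{proof}
Take the filtration of Corollary~\ref{C:graded}, and choose $\kappa'$ and $g$ by applying Lemma~\ref{L:local known}(b) to the $(M_i/M_{i-1})_\eta$. Shrink so that the nonzero coefficients of $g$ are units. Every nonzero element of the integral closure divides a nonzero element of $A$. So however we shrink $A'$, we can shrink $A$ so that every point with $\kappa_x$ algebraically closed extends to $A'$. In particular, the points of $A'$ above a dense set are dense.

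The pullbacks of the graded pieces are semistable by Lemma~\ref{L:spread}. So are the pullbacks of the $M/M_i$, by Lemma~\ref{L:extension} and descending induction. This proves (a).

For (b), $M_x$ becomes overconvergent over a finite separable extension of $\kappa_x((t))$. It is a direct summand of the pushforward of that pullback, hence overconvergent by Lemma~\ref{L:local known}(a).
\end{proof}

\section{Descent from the perfection}

So far the coefficients lie in a perfect ring. We now show that only finitely many $p$-th roots are needed, using analogues of Tate's normalized traces.

\begin{notation} \label{N:traces}
Let $R$ be a $p$-adically complete \'etale algebra over $W(k)\langle s_1,\dots,s_l\rangle$, with $R/p$ a domain. Give it the Frobenius lift $s_i \mapsto s_i^p$, and let $A$ be the perfection of $R/p$. Then $W(A)$ is the completed direct sum of the $Rs^\alpha$ for $\alpha \in (\ZZ[p^{-1}] \cap [0,1))^l$. Let $\pi_0$ be the projection onto $R$, and put
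\[
R_j = \varphi^{-j}(R), \qquad \pi_j = \varphi^{-j}\pi_0\varphi^j.
\]
The maps $\pi_j: W(A) \to R_j$ are $R_j$-linear projectors converging pointwise to the identity. We let them act on $\Gamma_A$ coefficientwise. They commute with $\theta$, and $\varphi\pi_{j+1} = \pi_j\varphi$. Shrinking $A$ corresponds to a completed localization of $R$.
\end{notation}

\begin{lemma} \label{L:deperfect}
Let $M$ be admissible and semistable, with a basis $e$ whose matrices have all their coefficients in $R[p^{-1}]$. After shrinking, there are an integer $j$ and a matrix $G \in \GL_n(\Gamma_A^\circ)$ with entries in $R_j\langle t,t^{-1}\rangle$ such that $eG$ is a basis of $M^+$.
\end{lemma}
\begin{proof}
By Lemma~\ref{L:lattices}(b), there is a basis $eG$ of $M^+$ with $G \in \GL_n(\Gamma_A^\circ)$. We may multiply $G$ on the right by $\GL_n(W(A)\llbracket t\rrbracket)$. Modulo $p$, this lets us replace $G$ with a sufficiently long truncation. Lift that truncation to a matrix of Laurent polynomials over some $R_{j_0}$, and absorb the lift into $e$.

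Now the matrices $N',\Phi'$ of $e$ have coefficients in $R_{j_0}[p^{-1}]$, and $G \equiv 1 \pmod p$. By successive approximation, we may also arrange that $G-1$ involves only negative powers of $t$. It suffices to prove that $G_j = \pi_jG$ equals $G$ for large $j$.

The matrices $N,\Phi$ of $eG$ satisfy
\begin{equation} \label{eq:gauge}
\theta G + N'G = GN, \qquad \Phi'\varphi(G) = G\Phi.
\end{equation}
The coefficients of $G$ tend to $0$, so $a_j = |G-G_j|$ tends to $0$. By \eqref{eq:gauge}, $N$ and $\Phi$ are then limits in norm of matrices defined over the $R_j[p^{-1}]$. Hence $N_j = \pi_jN$ and $\Phi_j = \pi_j\Phi$ converge in norm to $N$ and $\Phi$. We have
\[
\pi_j(GN) = G_jN_j + \pi_j((G-G_j)(N-N_j)),
\]
and likewise for $\Phi$. Applying $\pi_j$ to \eqref{eq:gauge}, for $j \geq j_0$, thus gives
\[
\theta G_j + N'G_j = G_jN_j + o(a_j), \qquad \Phi'\varphi(G_{j+1}) = G_j\Phi_j + o(a_j).
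\]
In terms of $h_j = G^{-1}G_j - 1$, which has norm $a_j$, these equations become
\begin{align*}
\theta h_j + [N,h_j] &= N_j - N + o(a_j), \\
\Phi\varphi(h_{j+1})\Phi^{-1} - h_j &= (\Phi_j-\Phi)\Phi^{-1} + o(a_j).
\end{align*}
The main terms on the right have no polar part. So Lemma~\ref{L:rigid} applies to the classes $w_j \in V(\End M)$ of the $h_j$, provided that $|w_j| = a_j$. This holds because $G_j - G$ involves only negative powers of $t$ and $|h_j - (G_j-G)| \leq a_j/p$. We conclude that $a_j = 0$ for large $j$.
\end{proof}

\section{Overconvergence from few curves}

We return to varieties and prove the main result (Theorem~\ref{T:main}). A set of geometric points of a scheme is called dense if its image is Zariski dense.

\begin{lemma} \label{L:section}
Let $\ol Y \to S$ be a smooth morphism of relative dimension $1$ between smooth varieties. Let $D$ be the image of a section, and let $\calE \in \FIsoc(\ol Y \setminus D)$. Suppose that for a dense set of geometric points $s$ of $S$, the restriction of $\calE$ to the punctured formal disc of $\ol Y_s$ at $D_s$ is overconvergent. Then $\calE$ is overconvergent along $D$.
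\end{lemma}
\begin{proof}
We may shrink $S$, and shrink $\ol Y$ around the generic point of $D$. So assume that $S = \Spec R/p$ as in Notation~\ref{N:traces}, that $\ol Y$ is affine, and that $D$ is cut out by a function $t$ defining an \'etale map to $\AAA^1_S$. Lift $\ol Y$ to a $p$-adically complete \'etale $R\langle t\rangle$-algebra $\calB$, and extend the Frobenius lift of $R$ to $\sigma$ on $\calB$ by $\sigma(t) = t^p$. We may also assume that $\calE$ is realized on a free $\calB\langle t^{-1}\rangle[p^{-1}]$-module, and has a slope filtration \cite[Theorem~3.12, Corollary~4.2]{notes}.

Choose $q$ so that the slopes of the $q$-Frobenius are integers. Expansion along $D$ gives an admissible module $M$, to which Theorem~\ref{T:local}(a) applies. Choose a smooth variety $S'$, dominant and generically finite over $S$, whose function field has perfection $\kappa'$ and on which the nonzero coefficients of $g$ are units. By Lemma~\ref{L:finite descent}, we may replace $\ol Y$ with a neighborhood of $u=0$ in its pullback along $g: \AAA^1_{S'} \to \AAA^1_S$. Thus we may assume that $M$ is semistable.

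Now apply Lemma~\ref{L:deperfect}, and use Lemma~\ref{L:finite descent} again to replace $R$ with $R_j$. After shrinking $\ol Y$, the matrix $G$ is invertible over $\calB\langle t^{-1}\rangle$. We obtain a basis of $\calE$ in which $N$ and $\Phi^{\pm1}$ have no polar part along $D$.

The same then holds for the remaining structure matrices. For $\partial = \partial/\partial s_i$, integrability gives $\theta N_\partial + [N,N_\partial] = \partial N$, so $\theta$ kills the class of $N_\partial$ in $V(\End M)$. This class vanishes by Corollary~\ref{C:theta}. The same corollary applies to the horizontal isomorphism $\sigma^*M \to M$ and its inverse.

An element of $\calB\langle t^{-1}\rangle$ with no polar part lies in $\calB$. So $\calE$ extends to a logarithmic connection with Frobenius structure over $\calB[p^{-1}]$, and in particular it is overconvergent within $\ol Y$.
\end{proof}

\begin{theorem} \label{T:closed}
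Let $\ol Y \to S$ be a smooth morphism of relative dimension $1$ between smooth varieties, and let $D \subset \ol Y$ be a divisor which is \'etale over $S$. Put $Y = \ol Y \setminus D$, and let $\calE \in \FIsoc(Y)$. Let $S^\dagger \subseteq S$ be the image of the set of geometric points $s$ for which $\calE|_{Y_s} \in \FIsoc(Y_s,\ol Y_s)$.
\begin{enumerate}
\item[(a)] If $S^\dagger$ is dense, then $\calE \in \FIsoc(Y,\ol Y)$.
\item[(b)] In general, $S^\dagger$ is Zariski closed.
\end{enumerate}
\end{theorem}
\begin{proof}
For (a), each component $D_1$ of $D$ gives a section after base change along $D_1 \to S$. By Lemmas~\ref{L:section} and \ref{L:finite descent}, $\calE$ is overconvergent along $D_1$. Now apply Lemma~\ref{L:known}(a,d).

For (b), let $S_1$ be an irreducible component of the closure of $S^\dagger$. By \cite[Theorem~4.1]{alterations}, there is a proper surjective generically finite morphism $S' \to S_1$ with $S'$ smooth. Part (a) applies to each component of $\ol Y \times_S S'$. Every geometric point of $S_1$ lifts to $S'$, so $S_1 \subseteq S^\dagger$.
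\end{proof}

\begin{lemma} \label{L:family}
Let $\ol X$ be a normal compactification of $X$, let $D \subseteq \ol X \setminus X$ be a prime divisor, and let $\calE \in \FIsoc(X)$. Let $\ol Y \to S$ be as in Lemma~\ref{L:section}, with section $D'$. Let $f: \ol Y \to \ol X$ map $\ol Y \setminus D'$ into $X$ and $D'$ dominantly to $D$. If $f^*\calE$ satisfies the hypothesis of Lemma~\ref{L:section}, then $\calE$ is overconvergent along $D$.
\end{lemma}
\begin{proof}
By Lemma~\ref{L:section}, after shrinking we have $f^*\calE \in \FIsoc(\ol Y \setminus D',\ol Y)$. Replace $S$ with a smooth subvariety which is dominant and generically finite over $D$, and keep the component of $\ol Y$ containing the section. The closure of $f(\ol Y)$ is irreducible and strictly contains $D$. So $f$ is dominant and generically finite, and the valuation of $D'$ extends that of $D$. Apply Lemma~\ref{L:finite descent}.
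\end{proof}

\begin{defn}
For $\ol X$ and $D$ as above, choose a smooth affine open $\ol U \subseteq \ol X$ meeting $D$, with \'etale coordinates $s_1,\dots,s_l,t$ such that $\ol U \setminus X = \ol U \cap D$ is cut out by $t$. A formal branch transversal to $D$ at $y \in (\ol U \cap D)(\ol k)$ has equations
\begin{equation} \label{eq:arc}
s_i = s_i(y) + \sum_{j \geq 1}c_{ij}t^j \qquad (i = 1,\dots,l).
\end{equation}
Such branches are thus the $\ol k$-points of $J = (\ol U \cap D) \times \Spec k[c_{ij}]$. We call $J$ a \emph{space of transversal arcs} to $D$.
\end{defn}

\begin{theorem} \label{T:main}
Let $X$ be a smooth variety over a perfect field, with a normal projective compactification $\ol X$, and let $\calE \in \FIsoc(X)$. Suppose that for each prime divisor $D \subseteq \ol X \setminus X$, there is a set $\Sigma_D$ of curves in $X$ on which $\calE$ is overconvergent, satisfying one of the following conditions.
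\begin{enumerate}
\item[(a)] The closures of the curves in $\Sigma_D$ have bounded degree, and their union meets $D$ in a Zariski dense subset.
\item[(b)] Those branches of the closures which are transversal to $D$ are Zariski dense in a space of transversal arcs to $D$.
\end{enumerate}
Then $\calE \in \FIsoc^\dagger(X)$.
\end{theorem}
\begin{proof}
By Lemma~\ref{L:divisors suffice}, it suffices to construct for each $D$ a family as in Lemma~\ref{L:family}.

In case (a), consider pairs consisting of a geometrically integral closed curve in $\ol X$, of bounded degree and meeting $X$, and a point of $D$ on it. These are parametrized by a $k$-scheme of finite type. The closure of the set of pairs coming from $\Sigma_D$ has an irreducible component $S_0$ which dominates $D$, and such pairs are dense in $S_0$.

Normalize the curve over an algebraic closure of $k(S_0)$. Choose a point above the marked point, and remove all other points which map to $\ol X \setminus X$. These data spread out to $\ol Y$, $D'$, and $f$ over a smooth variety $S$ which is dominant and generically finite over $S_0$. The geometric points of $S$ lying above pairs from $\Sigma_D$ are dense. At each of them, the punctured disc at $D'_s$ maps to a punctured disc at infinity on the normalization of a curve in $\Sigma_D$. Hence $f^*\calE$ is overconvergent there.

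In case (b), shrink $\ol U$ so that $\calE$ has a slope filtration on $\ol U \setminus D$. Let $A$ be the perfection of $\calO(J)$. For suitable $q$, pullback along the universal arc gives an admissible module, whose fibers are overconvergent on a dense set. By Theorem~\ref{T:local}(b), there is a nonzero $a \in \calO(J)$ such that $\calE$ is overconvergent on every arc at which $a \neq 0$.

Choose $m$ such that $a$ involves only the $c_{ij}$ with $j \leq m$. Let $S \subset J$ be the smooth variety on which $a \neq 0$ and $c_{ij} = 0$ for $j>m$. Then \eqref{eq:arc} defines a morphism $\AAA^1_S \to \AAA^{l+1}$. Take $\ol Y$ to be a neighborhood of the tautological section in $\AAA^1_S \times_{\AAA^{l+1}} \ol U$.
\end{proof}

\begin{cor} \label{C:lines}
A set of lines through the origin of $\AAA^n$ detects overconvergence of all objects of $\FIsoc(\AAA^n)$ if and only if it is Zariski dense in $\PP^{n-1}$.
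\end{cor}
\begin{proof}
Sufficiency is Theorem~\ref{T:main}(a) for $\ol X = \PP^n$. If the set is not dense, its lines lie in the zero locus of a nonconstant homogeneous polynomial $f$ over $k$. The $\ZZ_p$-valued Artin--Schreier--Witt character of $[f]$ is trivial on them, but has infinite inertia at infinity on a general line through the origin. Embedding $\ZZ_p$ in $\ZZ_p^\times$ gives a unit-root $F$-isocrystal. It is not overconvergent, since overconvergent unit-root objects have finite local monodromy by Tsuzuki's theorem \cite[Theorems~3.7 and 3.9]{notes}.
\end{proof}

The following special case contains \cite[Theorem~9.7]{gku}.

\begin{cor} \label{C:all curves}
An object of $\FIsoc(X)$ which is overconvergent on every curve is overconvergent. If $k$ is finite and $X$ is geometrically irreducible, it suffices to use smooth, geometrically irreducible curves defined over $k$.
\end{cor}
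\begin{proof}
By Lemma~\ref{L:known}(c), we may assume that $X$ is affine. The first assertion follows from Theorem~\ref{T:main}(b), as every polynomial arc is a branch of a curve. For the second, we may assume $\dim X \geq 2$. By repeated use of Lemma~\ref{L:bertini}, each finite jet \eqref{eq:arc} at a closed point $y$, with $c_{ij} \in k(y)$, is realized by a geometrically irreducible curve over $k$. These jets are dense, because each nonempty open subset of $D$ has closed points of arbitrarily large degree. So Theorem~\ref{T:main}(b) applies again.
\end{proof}

\section{A counterexample of unbounded degree}

In this section, $k$ is finite and curves are defined over $k$. Let $H_\infty = \{x_0=0\}$ be the complement of $\AAA^4$ in $\PP^4$.

\begin{defn}
Following \cite[Definition~2.1]{gku}, a sequence of smooth, geometrically irreducible, locally closed curves in $X$ is \emph{exhaustive} if it has two properties: each closed point lies on all but finitely many terms, and each finite set of tangent vectors at distinct closed points is tangent to infinitely many terms. We take tangent vectors at $x$ to be rational over $k(x)$, as the tangent line of a smooth curve is.
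\end{defn}

\begin{lemma} \label{L:split torsor}
Let $W \subsetneq H_\infty$ be closed. Let $X' \subset \AAA^4$ be a geometrically irreducible hypersurface whose closure meets $H_\infty \setminus W$, and let $\calT$ be a nonempty finite set of nonzero tangent vectors at distinct smooth closed points of $X'$. Let $Z \to X'$ be a smooth projective family of geometrically connected curves of genus $1$. Then $Z$ has a section over some geometrically irreducible closed curve $C \subset X'$ which is smooth at the base points of $\calT$, is tangent to $\calT$, and whose closure meets $H_\infty \setminus W$.
\end{lemma}
\begin{proof}
Over each base point $x$ of $\calT$, choose a $k(x)$-point $z$ of $Z$; this exists because $k(x)$ is finite. Lift the tangent vector to $z$. Choose a projective compactification of $Z$ mapping to $\PP^4$, and a closed point $z_\infty$ of it above $H_\infty \setminus W$.

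Apply Lemma~\ref{L:bertini} twice. Each time, require the section to contain $z_\infty$, and to be smooth and tangent to the lifted vector at each $z$. Require the first section to be transversal to the fiber $Z_x$ at $z$, so that it meets $Z_x$ in a finite set. Require the second to avoid the other points of these finite sets.

The result is a geometrically irreducible projective surface whose scheme-theoretic fiber over each $x$ is $z$. Its map to $\PP^4$ is therefore a closed immersion over a neighborhood of each $x$. Let $Y$ be the image. Then $Z$ has a section over $(Y \cap \AAA^4) \setminus \Delta$, where $\Delta$ is the closure of a proper closed subset of $Y \cap \AAA^4$ missing the points $x$.

The set $Y \cap H_\infty$ has pure dimension $1$ and is not contained in $W$, whereas $\Delta \cap H_\infty$ is finite. Choose a closed point $y \in Y \cap H_\infty$ outside $W \cup \Delta$. Choose a form $h$ of degree $a \geq 1$ vanishing on $\Delta$ but not at $y$ or at any $x$. The formula
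\[
\iota = (x_0^{a+1} : hx_0 : \cdots : hx_4)
\]
defines an immersion of $\{h \neq 0\}$ into $\PP^5$. It also defines a morphism on $\AAA^4$, sending $\{h=0\} \cap \AAA^4$ to $o = (1:0:\cdots:0)$. Apply Lemma~\ref{L:bertini} to the closure of $\iota(Y \cap \{h \neq 0\})$. Require the section to avoid $o$, to contain $\iota(y)$, and to be smooth and tangent to the given vector at each $\iota(x)$. Its preimage in $Y \cap \AAA^4$ is closed and misses $\Delta$, and is the desired curve.
\end{proof}

\begin{theorem} \label{T:counterexample}
Over any finite field, there are a unit-root object $\calE \in \FIsoc(\AAA^4)$ of rank $2$ and an exhaustive sequence of curves in $\AAA^4$ with the following properties.
\begin{enumerate}
\item[(a)] The restriction of $\calE$ to each curve extends to its smooth compactification. In particular, it is overconvergent and tame.
\item[(b)] The closures of the curves meet $H_\infty$ in a Zariski dense subset.
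\item[(c)] The object $\calE$ is not overconvergent.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\calA$ be an ordinary elliptic curve over $k$, and let $T$ be its \'etale $p$-adic Tate module. The \'etale isogenies $\calA/\calA[p^m]^0 \to \calA$ define a class $\epsilon \in H^1(\calA,T)$. By Artin--Schreier--Witt theory, there is $c \in W(k)^\times$ such that for affine $k$-schemes $Y$ of finite type,
\[
H^1(Y,T) = W(\calO(Y)^{\mathrm{perf}})/(cF-1), \qquad H^1(Y,T)/p^m = H^1(Y,T/p^m).
\]
For finite $Y$ the group $H^1(Y,T)$ is finite, because the eigenvalue of Frobenius on $T$ is not a root of unity.

We will use the following gluing property. Let $B,C \subset \AAA^4$ be closed, and let $\delta \in H^1(C,T)$ vanish on $B \cap C$. Then $\delta$ has a representative vanishing on $B \cap C$. This representative extends, component by component, to a Witt vector on the perfection of $\AAA^4$ which vanishes on $B$.

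Enumerate the proper closed subsets of $H_\infty$ as $W_1,W_2,\dots$, and enumerate the closed points of $\AAA^4$. Choose finite sets $\calT_n$ of nonzero tangent vectors at distinct closed points, such that $\calT_n$ has a vector at each of the first $n$ points, and every finite set of this kind is contained in infinitely many $\calT_n$. Let $\xi_0 \in H^1(\AAA^4,T)$ be the class of $[x_1]$. We construct closed curves $C_n$, morphisms $g_n: C_n \to \calA$, and classes $\xi_n \in H^1(\AAA^4,T)$ such that
\[
\xi_n|_{C_i} = g_i^*\epsilon \qquad (i \leq n).
\]

At step $n$, put $B = C_1 \cup \cdots \cup C_{n-1}$. By Lemma~\ref{L:bertini}, there is a hypersurface $X'$ as in Lemma~\ref{L:split torsor}, for $W_n$ and $\calT_n$, which contains no component of $B$. Choose $b$ such that $p^b$ kills $H^1(X' \cap B,T)$, and put $m = n+b$. Let $Z \to X' \times \calA$ be the $T/p^m$-torsor with class $\xi_{n-1} - \epsilon$. Its geometric fibers over $X'$ are isomorphic to $\calA/\calA[p^m]^0$. So Lemma~\ref{L:split torsor} gives $C_n \subset X'$ and $g_n$ with
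\[
g_n^*\epsilon - \xi_{n-1}|_{C_n} = p^m\delta, \qquad \delta \in H^1(C_n,T).
\]
The class $p^b\delta$ vanishes on $B \cap C_n$. It is thus the restriction of the class of a Witt vector $\delta_n$ on the perfection of $\AAA^4$ which vanishes on $B$. Put $\xi_n = \xi_{n-1} + p^n\delta_n$.

The limit $\xi = \xi_0 + \sum_n p^n\delta_n$ restricts to $g_n^*\epsilon$ on every $C_n$. It defines an extension of $\ZZ_p$ by $T$, hence a unit-root object $\calE$ of rank $2$ \cite[Theorem~3.7]{notes}. The smooth loci of the $C_n$ form an exhaustive sequence satisfying (b). Each $g_n$ extends to the smooth compactification, which gives (a).

Finally, $\xi \equiv \xi_0 \pmod p$, so the restriction of $\xi$ to the $x_1$-axis is ramified at infinity. As $T$ is torsion-free, the local monodromy is infinite. This gives (c), by \cite[Theorem~3.9]{notes}.
\end{proof}

\begin{remark}
The Frobenius eigenvalues of this $\calE$ are $1$ and powers of a fixed quadratic integer. So the answer to \cite[Question~10.7]{gku} stays negative under the hypothesis of uniform algebraicity suggested in \cite[Remark~10.8]{gku}.
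\end{remark}

\section{A remaining question}

For curves of unbounded degree, density of their points on the boundary is insufficient by Theorem~\ref{T:counterexample}, while density of their jets of all orders is sufficient by Theorem~\ref{T:main}(b). We have not settled the intermediate case.

\begin{question}
In Theorem~\ref{T:main}(b), does it suffice for the first-order jets of the transversal branches to be dense? In particular, if $\ol X$ is smooth, does an exhaustive sequence of curves in $\ol X$, rather than in $X$, detect overconvergence?
\end{question}

\begin{thebibliography}{99}

\bibitem{blickle}
M. Blickle, Minimal $\gamma$-sheaves, \textit{Algebra Number Theory} \textbf{2} (2008).

\bibitem{cp}
F. Charles and B. Poonen, Bertini irreducibility theorems over finite fields, \textit{J. Amer. Math. Soc.} \textbf{29} (2016); arXiv:1311.4960.

\bibitem{cc}
F. Cherbonnier and P. Colmez, Th\'eorie d'Iwasawa des repr\'esentations $p$-adiques d'un corps local, \textit{J. Amer. Math. Soc.} \textbf{12} (1999).

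\bibitem{ct}
B. Chiarellotto and N. Tsuzuki, Log-growth filtration and Frobenius slope filtration of $F$-isocrystals at the generic and special points, \textit{Doc. Math.} \textbf{16} (2011).

\bibitem{alterations}
A.J. de Jong, Smoothness, semi-stability and alterations, \textit{Publ. Math. IH\'ES} \textbf{83} (1996).

\bibitem{dejong-bt}
A.J. de Jong, Homomorphisms of Barsotti--Tate groups and crystals in positive characteristic, \textit{Invent. Math.} \textbf{134} (1998).

\bibitem{gku}
T. Grubb, K.S. Kedlaya, and J. Upton, A cut-by-curves criterion for overconvergence of $F$-isocrystals, arXiv:2202.03604.

\bibitem{curve}
K.S. Kedlaya, Semistable reduction for overconvergent $F$-isocrystals on a curve, \textit{Math. Res. Lett.} \textbf{10} (2003); arXiv:math/0202247.

\bibitem{ff}
K.S. Kedlaya, Full faithfulness for overconvergent $F$-isocrystals, in \textit{Geometric Aspects of Dwork Theory}, de Gruyter, 2004; arXiv:math/0110125.

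\bibitem{covers}
K.S. Kedlaya, More \'etale covers of affine spaces in positive characteristic, \textit{J. Algebraic Geom.} \textbf{14} (2005); arXiv:math/0303382.

\bibitem{notes}
K.S. Kedlaya, Notes on isocrystals, \textit{J. Number Theory} \textbf{237} (2022); arXiv:1606.01321.

\bibitem{shiho-curves}
A. Shiho, Cut-by-curves criterion for the overconvergence of $p$-adic differential equations, \textit{Manuscripta Math.} \textbf{132} (2010); arXiv:0906.4383.

\bibitem{shiho-purity}
A. Shiho, Purity for overconvergence, \textit{Selecta Math.} \textbf{17} (2011); arXiv:1007.3345.

\bibitem{tsuzuki}
N. Tsuzuki, Minimal slope conjecture of $F$-isocrystals, \textit{Invent. Math.} \textbf{231} (2023); arXiv:1910.03871.

\end{thebibliography}

\end{document}
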